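\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{deftn}[theo]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\dual}[1]{{}^{\vee}#1}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Tr}{\operatorname{Tr}}

\title{Spherical varieties, translation functors and micro-packets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
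\maketitle

\begin{abstract}
Let $X$ be a unimodular homogeneous spherical variety of a real reductive group $G$. We prove that every representation in the support of $L^2(X(\R))$ belongs to an Arthur packet, in the sense of Adams, Barbasch and Vogan, whose parameter factors through the $L$-group of $X$, viewed as a subgroup of the $L$-group of $G$. The discrete series have elliptic parameters. This is the support conjecture of Sakellaridis and Venkatesh at the real place. The proof uses no classification of discrete series. Its main ingredient is a translation principle for the eigenspaces of the invariant differential operators on $X$, which we deduce from a maximum principle on $X(\C)$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group over $\R$, with $L$-group $\dual{G}^\Gamma$. To an Arthur parameter $\psi:W_\R\times\mathbf{SL}(2,\C)\to\dual{G}^\Gamma$, Adams, Barbasch and Vogan \cite{ABV} attach a packet $\Pi_\psi$ by means of characteristic cycles. It is hard to tell from the definition whether a representation met in harmonic analysis lies in a given packet. For representations with cohomology this was settled by Arancibia Robert \cite{Ara}, who identified the packets of Adams and Johnson \cite{AJ} with micro-packets.

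Sakellaridis and Venkatesh predict a much larger supply of members of Arthur packets. Let $X$ be a homogeneous quasi-affine $G$-variety, defined over $\R$, with an invariant volume form. Suppose that $X$ is \textbf{spherical}, that is, a Borel subgroup of $G(\C)$ has an open orbit in $X(\C)$. By \cite{SV} and \cite{KS}, $X$ determines:
\begin{itemize}
\item a Levi subgroup $\dual{L}$ of $\dual{G}$, with its principal morphism $\psi_X:\mathbf{SL}(2,\C)\to\dual{L}$;
\item a reductive subgroup $\dual{G}_X^\Gamma=\dual{G}_X\rtimes\Gamma$ of $\dual{G}^\Gamma$ commuting with $\psi_X$ (see Section \ref{sec:dual}).
\end{itemize}
A parameter $\psi$ is \textbf{$X$-distinguished} if its restriction to $\mathbf{SL}(2,\C)$ is $\psi_X$ and $\psi(W_\R)\subset\dual{G}_X^\Gamma$. Conjecture 1.3.1 \cite{SV} says that the Plancherel measure of $X$ is supported on the packets of these parameters. Conjecture 16.2.2 \cite{SV} predicts in addition that the discrete series have elliptic parameters. We prove both statements over $\R$.

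\begin{theo}\label{theo:main}
Let $\pi$ be an irreducible unitary representation of $G(\R)$.
\begin{enumerate}[i.]
\item If $\pi$ is in the support of $L^2(X(\R))$, then $\pi\in\Pi_\psi$ for an $X$-distinguished Arthur parameter $\psi$.
\item If $\pi$ is a subrepresentation of $L^2(X(\R))$, then $\psi$ can be chosen so that the centralizer of $\psi(W_\R)$ in $\dual{G}_X$ is finite.
\end{enumerate}
\end{theo}

The group $G$ need not be classical or quasi-split, and $X$ need not be symmetric, affine or wavefront. Two limits of the statement should be noted. The dual group of \cite{SV} is in general a finite cover of our $\dual{G}_X$. The two agree when the weight lattice of $X$ is saturated, and otherwise we do not show that $\psi$ lifts to the cover. We also say nothing about multiplicities or Plancherel densities.

For symmetric spaces, the discrete series were classified by Flensted-Jensen and Oshima-Matsuki \cite{FJ,OM}. M{\oe}glin and Renard \cite{MR} verified the conjecture for these discrete series when $G$ is classical, and Gan and Gomez \cite{GG} treated a number of examples by the theta correspondence. For general $X$ the spectrum is built from twisted discrete series \cite{DKKS}, whose infinitesimal characters have real parts in a lattice \cite{KKOS}. Harris and Oshima \cite{HO} showed that the representations in the support whose infinitesimal character is far from the walls are induced from characters of real forms of $L$. Two questions remain: which characters occur, and what happens near the walls, where one must rule out complementary series, for example.

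Here is an overview of the proof. The invariant differential operators on $X$ have eigenvalues $\lambda$ in a vector space $\fa^*$, modulo a Weyl group. For each weight $\mu$ of $X$ we construct operators $\mathsf T_\mu$ and $\mathsf S_\mu$ which raise and lower the eigenvalue by $\mu$, and whose composition is a polynomial $b_\mu(\lambda)$. Theorem \ref{theo:translation} says that $b_\mu(\lambda)\neq0$ when $\mu$ is generic and points roughly in the direction of $\re\lambda$. So no eigenfunction is lost by translating away from the origin. Far from the walls, a semiclassical argument restricts the characters that can occur (Proposition \ref{prop:generic}). A contour shift carries this information back to the whole spectrum (Theorem \ref{theo:spectrum}). Finally we follow the resulting representations on the variety of geometric parameters. These steps occupy Sections \ref{sec:translation}, \ref{sec:plancherel} and \ref{sec:micro}.

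Several ideas come from elsewhere. Translation of discrete series of a group goes back to Zuckerman \cite{Zu}, and Theorem \ref{theo:translation} is an analogue of the cyclicity theorem of Kostant and Helgason \cite{He}. The localized vectors of Section \ref{sec:generic} are in the spirit of \cite{NV}. Proposition \ref{prop:fair} adapts the method of Adams, Ionov, Mason-Brown and Vogan \cite{AIMV} and of Yang \cite{Ya}. Its last step is a form of the three parabolics theorem of \cite{AIMV}, for which we give a short proof in the principal case.

\section{Translation of eigenspaces}\label{sec:translation}

In this section we work over $\C$. Fix a Borel subgroup with maximal torus $T$, a point $x_0$ of its open orbit, and write $X=G/H$. Let $P=LU$ be the stabilizer of the open orbit. Let $\rho$ and $\rho_L$ be the half-sums of the positive roots in $U$ and in $L$. We fix an inner product on $X^*(T)\otimes\R$, invariant under the Weyl group $W$ and the Galois involution $\sigma$ of the based root datum, and extend it bilinearly.

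Write $E_\nu$ for the simple module of extremal weight $\nu$. Then $\C[X]=\bigoplus_{\nu\in\Lambda^+}E_\nu$ for a monoid $\Lambda^+$. Let $f^\nu\in E_\nu$ be the highest weight vector with $f^\nu(x_0)=1$, let $\Lambda$ be the lattice generated by $\Lambda^+$, and put
$$\fa^*_\R=\Lambda\otimes\R,\qquad \fa^*=\Lambda\otimes\C,\qquad R=\C[\fa^*].$$
The open orbit is the product of $U$ and a torus quotient of $L$. Contracting the volume form with the corresponding vector fields gives $f^{2\rho}$, so this function is regular and vanishes off the open orbit. Hence $\rho$ is interior to the cone spanned by $\Lambda^+$, and $L$ is the centralizer of $\fa^*$. We choose a basis $\mu_1,\dots,\mu_r\in\Lambda^+$ of $\fa^*$ whose sum $\mu_+$ is a multiple of $2\rho$.

We use the following results of Knop \cite{Kn90,Kn94a,Kn94b}.
\begin{enumerate}
\item[K1.] The algebra $Z$ of invariant differential operators on $X$ is $R^{W_X}$, where $z$ acts on $E_\nu$ by $z(\nu+\rho)$. The eigenvalue $\xi$ of $Z$ gives the infinitesimal character $\xi+\rho_L$. The group $W_X$ is induced by a subgroup of $W$, and is the reflection group whose simple roots are the spherical roots. The weight $\rho$ is strictly dominant for it. These objects do not change if $H$ is replaced by $H^0$.
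\item[K2.] The image of the moment map $T^*X\to\fg^*$ has closure $\overline{G\cdot\fa^*}$. The symbols of $Z$ define a flat map $\fh^\perp\to\fa^*/W_X$. The $H$-translates of the points $(d\log f^\xi(x_0),\xi)$ are dense in the reduced scheme $\fh^\perp\times_{\fa^*/W_X}\fa^*$.
\item[K3.] Let $\overline X$ be a smooth toroidal completion. Then $Z$ consists of logarithmic differential operators, that is, of sections of $\mathcal O_{\overline X}\cdot U(\fg)$. Along a boundary divisor $D$ the module $E_\nu$ has order $\langle\nu,v_D\rangle$, with $v_D$ antidominant for $W_X$. For an orbit $O$, the open orbit $X_O$ of its normal bundle is spherical with the same $P$ and $\Lambda$. Its Weyl group $W_O$ is the stabilizer of the $v_D$ with $D\supset O$. The algebra $Z$ acts on $X_O$ through $R^{W_X}\subset R^{W_O}$, and the Euler operator of $D$ is $\langle\xi-\rho,v_D\rangle$.
\end{enumerate}
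Transposition acts on $Z$ by $\xi\mapsto-\xi$. Indeed this holds on symbols and on the center of $U(\fg)$, over which $Z$ is finite.

The $(\fg,H)$-module
$$\mathsf N=R\otimes_Z U(\fg)/U(\fg)\fh$$
is free over $R$ by (K2). We view $f^\nu$ as a section of a line bundle $\mathcal L_\nu$ on $P\backslash G$, on which $\fg$ acts by right differentiation. Complex powers make sense formally on the open set $f^{\mu_+}\neq0$. For $\nu\in\Lambda$ we put
$$\mathsf N(\nu)=(U(\fg)\otimes R)\,f^{\xi+\nu-\rho}.$$
The surjection $\mathsf N\to\mathsf N(0)$ is injective on symbols by (K2), so it is an isomorphism. Thus $\mathsf N(\nu)$ is $\mathsf N$ with the action of $R$ shifted by $\nu$.

By the theorem of Sabbah and Gyoja \cite{Gy}, locally on $P\backslash G$ there is a differential operator, polynomial in $\xi$, which sends
\begin{equation}\label{eq:gyoja}
f^{\xi+\mu_+-\rho}\longmapsto\prod_j\bigl(\theta_j(\xi-\rho)+c_j\bigr)\,f^{\xi-\rho}.
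\end{equation}
Here the $c_j$ are positive rational numbers and the $\theta_j$ are non-zero rational linear forms with $\theta_j(\mu_i)\geq0$. Let $\Theta$ consist of the $\theta_j$ and the restrictions to $\fa^*$ of the coroots of $U$. Then $\theta(\rho)>0$ for all $\theta\in\Theta$. We call a height one prime of $R$ \textbf{special} if it is generated by $\theta-c$ with $\theta\in\Theta$ and $c\in\mathbb Q$.

For $\mu\in\Lambda$ define
\begin{equation}\label{eq:pmu}
p_\mu(\xi)=\prod_{\kappa}\bigl(2\langle\xi+\rho_L,\kappa\rangle+\langle\kappa,\kappa\rangle\bigr),
\end{equation}
where $\kappa$ runs over the non-zero weights such that $\kappa-\mu$ is the highest weight of an $L$-type of $E_\mu^*$. The factors are the differences between the Casimir eigenvalues at $\xi+\kappa+\rho_L$ and at $\xi+\rho_L$. If $\re\lambda$ and $\mu$ lie in a common closed Weyl chamber of $G$, then $\langle\re\lambda,\kappa\rangle\geq0$ and $\langle\rho_L,\kappa\rangle\geq0$, so $p_\mu(\lambda)\neq0$.

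\begin{lem}\label{lem:coherent}
To each height one prime $\fp$ of $R$ one can attach $R_\fp$-torsion-free $(\fg,H)$-modules $\mathsf M(\nu)$, $\nu\in\Lambda$, compatibly with translation of $\fp$ by $\Lambda$, so that:
\begin{enumerate}[i.]
\item $\mathsf M(\nu)=\mathsf N(\nu)_\fp$ if $\fp$ is not special, or if $\fp=(\theta-c)$ and $c+\theta(\nu)\geq\theta(\rho)$.
\item Over the fraction field of $R$, the modules $\mathsf M(\nu)$ and $\mathsf N(\nu)$ are equal and absolutely simple.
\item If $p_\mu\notin\fp$, then $\mathsf M(0)$ is a direct summand of $E_\mu\otimes\mathsf M(\mu)$, namely a generalized eigenspace of the Casimir operator.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\mathcal D$ denote the relevant sheaf of twisted differential operators with coefficients in $R_\fp$, and put $\mathcal M_\nu=\mathcal L_{-\nu}\otimes\mathcal Df^{\xi+\nu-\rho}$. These sheaves decrease when an element of $\Lambda^+$ is added to $\nu$. For $\nu$ as in $(i)$, Equation (\ref{eq:gyoja}) gives $\mathcal M_\nu=\mathcal M_{\nu+k\mu_+}$ for all $k\geq0$. Since $\mu_+$ is interior to the cone, all these $\nu$ give the same sheaf $\mathcal M$. Put $\mathsf M(\nu)=\Gamma(\mathcal M\otimes\mathcal L_\nu)$.

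For $\nu$ as in $(i)$, no positive coroot takes a non-positive integer value on $\xi+\nu+\rho_L$ modulo $\fp$. Indeed, a coroot of $U$ taking an integer value restricts to a positive multiple of $\theta$, so its value is at least its value on $\rho+\rho_L$. After pulling back to the flag variety, the theorem of Beilinson and Bernstein \cite{BB}, whose proof works over $R_\fp$, shows that $\Gamma$ is exact and that $\mathsf M(\nu)$ is generated by $f^{\xi+\nu-\rho}$. This is $(i)$.

Over the fraction field, $\mathcal M$ is generated by $f^{\xi+k\mu_+-\rho}\mathcal L_{-k\mu_+}$ for every $k$. It is therefore the minimal extension of a connection of rank one, and $(ii)$ follows from \cite{BB}.

Finally, $E_\mu\otimes\mathcal M\otimes\mathcal L_\mu$ has a filtration indexed by the $L$-types of $E_\mu^*$. One graded piece is $\mathcal M$, and the Casimir eigenvalues on the others differ from that on $\mathcal M$ by the factors of $p_\mu$. This gives $(iii)$.
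\end{proof}

By Lemma \ref{lem:coherent}, the $R$-modules of $R$-linear $(\fg,H)$-maps from $E_\mu\otimes\mathsf N(\mu)$ to $\mathsf N$, and from $\mathsf N$ to $E_\mu\otimes\mathsf N(\mu)$, have rank one. The targets are free over $R$, so these modules are reflexive, hence free. Choose generators
$$\mathsf T_\mu:E_\mu\otimes\mathsf N(\mu)\to\mathsf N,\qquad \mathsf S_\mu:\mathsf N\to E_\mu\otimes\mathsf N(\mu).$$
Their composition on $\mathsf N$ is a non-zero polynomial $b_\mu\in R$. For a height one prime $\fp$,
\begin{equation}\label{eq:summand}
b_\mu\notin\fp\quad\Longleftrightarrow\quad\mathsf N_\fp\text{ is a direct summand of }E_\mu\otimes\mathsf N(\mu)_\fp.
\end{equation}

Let $\Delta\in R$ be the product of the positive roots of $W_X$, and let $\Tr$ be the sum over $W_X$. The pairing $\Tr(rr'/\Delta)$ identifies the free $Z$-module $R$ with its dual. So, on any space $\mathcal C$ of functions on $X$ stable under differential operators, $\mathsf T_\mu$ and $\mathsf S_\mu$ define $G$-equivariant differential operators
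\begin{equation}\label{eq:shift}
\mathcal C_R\xrightarrow{\ \mathsf T_\mu\ }\mathcal C_R\otimes E_\mu^*\xrightarrow{\ \mathsf S_\mu\ }\mathcal C_R,\qquad
r(\xi)\,\mathsf T_\mu=\mathsf T_\mu\,r(\xi+\mu),\qquad \mathsf S_\mu\mathsf T_\mu=b_\mu,
\end{equation}
where $\mathcal C_R=R\otimes_Z\mathcal C$. Transposition exchanges $\mathsf T_\mu$ and $\mathsf S_{-\mu}$. Hence, up to non-zero constants,
\begin{equation}\label{eq:symmetry}
b_{-\mu}(-\xi)=b_\mu(\xi)=b_{w\mu}(w\xi),\qquad w\in W_X.
\end{equation}

\begin{theo}\label{theo:translation}
Let $\lambda\in\fa^*$ and $\mu\in\Lambda$. Suppose that $\theta(\mu)\neq0$ and $\theta(\mu)\theta(\re\lambda)\geq0$ for all $\theta\in\Theta$. Then $b_\mu(\lambda)\neq0$.
\end{theo}

The proof needs one analytic fact. Let $G_c$ be a maximal compact subgroup of $G(\C)$. Let $\mathcal R$ be the set of $W_X$-dominant $\lambda\in\fa^*_\R$ which lie on at most one wall of $W_X$ and satisfy $\rho-\lambda=\sum c_i\mu_i$ with all $c_i>0$. The algebra $Z$ acts on $C^\infty(X(\C))$ by holomorphic differential operators.

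\begin{lem}\label{lem:maximum}
Let $\lambda\in\mathcal R$. Let $\Phi\neq0$ be a real, smooth, $G_c$-invariant function of uniform moderate growth on $X(\C)$, on which $Z$ acts by $\lambda$. Consider the component of $E_{\mu_+}\cdot\Phi$ with generalized eigenvalue $\lambda+\mu_+$. If $\lambda$ is regular, this component is non-zero. If $\lambda$ is on a wall, $Z$ does not act on it by scalars.
\end{lem}

We prove the lemma at the end of the section.

\begin{proof}[Proof of Theorem \ref{theo:translation}]
It suffices to show that $b_\mu$ lies in no height one prime $\fp$ vanishing at $\lambda$. We have $p_\mu(\lambda)\neq0$, so for non-special $\fp$ this follows from Lemma \ref{lem:coherent} and (\ref{eq:summand}).

Let $\fp=(\theta-c)$ be any special prime with $c\geq0$. We claim that
\begin{equation}\label{eq:claim}
\mathsf N_\fp\cong\mathsf M(0)\quad\text{if }\mathcal R\text{ meets the hyperplane }\theta=c\text{ in a relatively open non-empty set.}
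\end{equation}
We have $\mathsf N(\mu_+)_\fp=\mathsf M(\mu_+)$. Also $p_{\mu_+}\notin\fp$, because the hyperplane meets $\R_{\geq0}\mu_+$. So the image of $\mathsf T_{\mu_+}$ in $\mathsf N_\fp$ is isomorphic to $\mathsf M(0)$, and we must show that the cokernel vanishes at $\fp$.

Suppose it does not. The cokernel is killed by $b_{\mu_+}$, so its reduction modulo $\fp$ is generically non-zero. By generic freeness it has a simple quotient $N$ at a rational point $\lambda_0\in\mathcal R$. Let $n\in N$ be the image of $1$. We have $N=\Gamma(\mathcal I)$ for a simple $H^0$-equivariant twisted $\mathcal D$-module $\mathcal I$ on the flag variety, with rational dominant twist. This is the minimal extension of a unitary twisted local system on an orbit. By \cite{Ka} it has a non-degenerate Hermitian pairing with values in distributions. Since $n$ generates $\mathcal I$, the pairing of $n$ with itself is a non-zero $H^0$-invariant distribution. The Poisson transform is injective at a dominant parameter \cite{He}. So the transform $\Phi$ of this distribution is a function on $G/H^0$ as in Lemma \ref{lem:maximum}, and its holomorphic right derivatives span $N$.

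For $z\in Z$ and $\phi\in E_{\mu_+}$ consider the operator
$$\prod_{\nu\neq\mu_+}\bigl(z-z(\xi+\nu)\bigr)\circ\phi,$$
where $\nu$ runs over the weights of $E_{\mu_+}$ in $\fa^*$. Testing on the summands of $\C[X]$ shows that it raises the eigenvalue by $\mu_+$. It is therefore a multiple of $\mathsf T_{\mu_+}$, and at $\xi=\lambda_0$ it kills $\Phi$. If $\lambda_0+\nu=w(\lambda_0+\mu_+)$ with $w\in W_X$, dominance gives $|\nu|^2\geq|\mu_+|^2+|w\lambda_0-\lambda_0|^2$, so $w$ fixes $\lambda_0$. Hence, for generic $z$, no factor vanishes at $\lambda_0+\mu_+$ if $\lambda_0$ is regular, and just one does if $\lambda_0$ is on a wall. This contradicts Lemma \ref{lem:maximum} and proves (\ref{eq:claim}).

If $0<c<\theta(\rho)$, the hyperplane meets the open segment from $0$ to $\rho$, which is interior to $\mathcal R$. Together with Lemma \ref{lem:coherent}$(i)$, this gives $\mathsf N_\fp\cong\mathsf M(0)$ for all $c>0$. Translating $\fp$, we get $\mathsf N(\nu)_\fp\cong\mathsf M(\nu)$ whenever $c+\theta(\nu)>0$.

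Now let $\theta(\nu)>0$, and suppose that $c>0$, or that $c=0$ and (\ref{eq:claim}) applies. The hyperplane meets $\R_{\geq0}\nu$, so $p_\nu\notin\fp$. Lemma \ref{lem:coherent}$(iii)$ and (\ref{eq:summand}) give $b_\nu\notin\fp$. The first equality in (\ref{eq:symmetry}) gives the same result with the signs of $c$ and $\theta(\nu)$ reversed. Finally, $\mathcal R$ contains all small dominant points lying on at most one wall. So every real hyperplane through $0$ has a $W_X$-conjugate which is non-special or satisfies (\ref{eq:claim}). As $p_\nu(0)\neq0$ for all $\nu$, the second equality in (\ref{eq:symmetry}) settles the remaining cases with $c=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:maximum}]
We suppose that the conclusion fails. The argument for regular $\lambda$ is complete in itself, and is used once in the case of a wall.

\textit{Supersolutions.} On $G_c$-invariant functions the Casimir operator $\Omega$ is the Laplacian of $G_c\backslash G(\C)$, and $\Omega\Phi=(|\lambda|^2-|\rho|^2)\Phi$. Let $\phi_i:X\to E_{\mu_i}^*$ be the evaluation map, and give $E_{\mu_i}^*$ a $G_c$-invariant norm. Then $\Omega\|\phi_i\|^2=\langle\mu_i,\mu_i+2\rho\rangle\|\phi_i\|^2$. The gradient $m_i$ of $\log\|\phi_i\|^2$ is the moment map of $\mathbb P(E_{\mu_i}^*)$, so $\langle m_i,m_j\rangle\leq\langle\mu_i,\mu_j\rangle$. For $u=\prod\|\phi_i\|^{-2c_i}$ we find
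\begin{equation}\label{eq:super}
(\Omega-|\lambda|^2+|\rho|^2)u=-\omega u,\qquad
\omega=\sum_ic_i\bigl(|\mu_i|^2-|m_i|^2\bigr)+\sum_{i,j}c_ic_j\bigl(\langle\mu_i,\mu_j\rangle-\langle m_i,m_j\rangle\bigr).
\end{equation}
The function $\omega$ extends continuously to $\overline X$, and is a polynomial in the $c_i$ with non-negative coefficients. If $t_D$ is a local equation of $D$, then $u\asymp\prod|t_D|^{2\kappa_D}$ with $\kappa_D=\langle\lambda-\rho,v_D\rangle$.

If $\lambda$ is regular put $\tilde u=u$. If $\lambda$ is on the wall of the spherical root $\gamma$, let $s$ be the derivative of $\log u$ with respect to $\lambda$ in the direction $\gamma$. Then
$$s=\sum_D2\langle\gamma,v_D\rangle\log|t_D|+O(1)$$
is bounded below. In this direction the derivative of $|\lambda|^2$ is zero and that of $\omega$ is $O(\omega)$. We differentiate (\ref{eq:super}) and put $\tilde u=(s+C)u$ with $C$ large. In both cases $\tilde u>0$ and
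\begin{equation}\label{eq:super2}
(\Omega-|\lambda|^2+|\rho|^2)\tilde u\leq-\omega u.
\end{equation}

\textit{The bound $\Phi=O(u)$.} Fix $D$ and put $\vartheta=t_D\partial/\partial t_D$. By (K3), modulo $t_D$ times logarithmic derivatives of $\Phi$, every logarithmic derivative of $\Phi$ is killed by a fixed polynomial in $\vartheta$. Its roots are the numbers $\langle w\lambda-\rho,v_D\rangle$, and the least of them is $\kappa_D$. The same holds for $\bar\vartheta$.

Start with a bound for all derivatives by a monomial in the $|t_{D'}|$. Integration of the resulting radial equation improves the exponent of $|t_D|$ and leaves the other exponents unchanged. After finitely many steps we get
$$\Phi=\Psi+O(|t_D|^{2\kappa_D+\epsilon}),$$
with derivatives, and with the same exponents in the other variables. Here $\Psi$ is a real $G_c$-invariant function of uniform moderate growth on $X_D$, on which $Z$ acts by $\lambda$ and on which $\vartheta-\kappa_D$ and $\bar\vartheta-\kappa_D$ are nilpotent. Since $\vartheta-\bar\vartheta$ generates a circle action, it kills $\Psi$.

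The value $\kappa_D$ is attained only on $W_D\lambda$. So $R^{W_D}$ acts on $\Psi$ through a local algebra, of length $2$ if $\lambda$ is on the wall of $\gamma$ and $s_\gamma\notin W_D$, and of length $1$ otherwise. If the length is $1$, then $\Psi$ has no logarithm.

If the length is $2$, then $\Psi_1=(\vartheta-\kappa_D)\Psi$ is a real eigenfunction on $X_D$, with the $W_D$-regular eigenvalue $\lambda$. Our assumption passes to leading terms, so $Z$ acts by scalars on the $(\lambda+\mu_+)$-component of $E_{\mu_+}\Psi$. Since $\lambda+\mu_+$ is regular, $R^{W_D}$ acts semisimply on it, and in particular $\vartheta$ does. Therefore the $(\lambda+\mu_+)$-component of $E_{\mu_+}\Psi_1$ is zero. The regular case for $X_D$ gives $\Psi_1=0$, so again there is no logarithm. Treating the divisors one after another, we obtain $\Phi=O(u)$.

\textit{The maximum principle.} Changing the sign of $\Phi$ if necessary, we have $0<c=\sup\Phi/\tilde u<\infty$. Choose $x_k\in X$ approaching the supremum and converging to a point of an orbit $O\subset\overline X$. If $\lambda$ is on a wall, $s(x_k)$ is bounded because $\Phi=O(u)$. Along a subsequence, the functions $\Phi(gx_k)/\tilde u(x_k)$ and $\tilde u(gx_k)/\tilde u(x_k)$ converge in $C^\infty(G(\C))$ to functions $\Phi_\infty\leq c\,\tilde u_\infty$, with equality at $g=1$. By (\ref{eq:super2}) and the strong maximum principle, $\Phi_\infty=c\,\tilde u_\infty$ and $\omega$ vanishes on $O$.

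Hence on $X_O$ the leading terms of the $\phi_i$ are, at each point, highest weight vectors for a common Borel subgroup. They map $X_O$ onto a horospherical variety of dimension $\dim G/P+r=\dim X$. So $X_O$ is horospherical and $W_O$ is trivial.

If $\lambda$ is on a wall, it follows that $\langle\gamma,v_D\rangle<0$ for some $D\supset O$. Then $s(x_k)\to\infty$, a contradiction. If $\lambda$ is regular, then $Z$ acts on $X_O$ through its torus of automorphisms, and $E_{\mu_+}\Phi_\infty$ consists of eigenfunctions with eigenvalue $\lambda+\mu_+$. By assumption, some $z\in Z$ with $z(\lambda+\mu_+)\neq0$ kills $E_{\mu_+}\Phi$. As $z$ is a logarithmic operator, it kills $E_{\mu_+}\Phi_\infty$ too. This is again a contradiction.
\end{proof}

\section{The Plancherel measure}\label{sec:plancherel}

We now use the real structure. Let $K$ be a maximal compact subgroup of $G(\R)$, with complexified Cartan decomposition $\fg=\mathfrak k\oplus\mathfrak s$.

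The multiplicities in $L^2(X(\R))$ are finite, and $Z$ is commutative and stable under formal adjoints. By uniqueness of the Plancherel decomposition, $Z$ acts by normal operators on almost every multiplicity space. So we may write
$$L^2(X(\R))=\int^\oplus\pi_\upsilon\,d\upsilon,$$
with $\pi_\upsilon$ irreducible, and with continuous maps $f\mapsto f_\upsilon$ from $C_c^\infty(X(\R))$ to $\pi_\upsilon^\infty$ such that $(zf)_\upsilon=z(\lambda_\upsilon)f_\upsilon$.

By Theorem 11.1 \cite{DKKS}, almost every $\pi_\upsilon$ is a twisted discrete series of a boundary degeneration of $X$. By Theorem 1.1 \cite{KKOS}, the real parts of the infinitesimal characters of these lie in a lattice. Thus the $\re\lambda_\upsilon$ lie in a closed discrete set. Let $\mathcal H_x$ be the part of $L^2(X(\R))$ where $\re\lambda_\upsilon\in W_Xx$. Every representation in the support of $L^2(X(\R))$ is weakly contained in some $\mathcal H_x$.

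The formula for transposition gives $\tau\lambda_\upsilon=-\bar\lambda_\upsilon$ for some $\tau\in W_X\sigma$. We may choose $\tau$ to preserve a positive system for the stabilizer of $\lambda_\upsilon$, and then $\tau^2=1$. Let $V_\tau\subset\fa^*_\R$ be its fixed space. It follows that the spectrum of $Z$ lies in a locally finite union of \textbf{flats}
$$x'+iV_\tau,\qquad x'\perp V_\tau.$$
Unitary representations containing a given $K$-type have infinitesimal characters with bounded real parts. So the spectrum of a $K$-finite vector lies in finitely many flats. Let $\mathfrak V$ be the set of intersections of the spaces $V_\tau$, and let $\mathrm{pr}_V$ denote the orthogonal projection on $V$.

We fix $x$ for the rest of the paper. Call $\zeta\in\fa^*$ \textbf{generic} if its centralizer is $L$, if every $w\in W$ with $w\zeta\in\fa^*$ preserves $\fa^*$, and if $T^*X\to\overline{G\cdot\fa^*}$ is smooth over a neighbourhood of $\zeta$. Choose $\mu_0\in4\Lambda$ in general position, with direction close to that of $x$ if $x\neq0$. Then:
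\begin{itemize}
\item $\theta(\mu_0)\neq0$ and $\theta(\mu_0)\theta(x)\geq0$ for all $\theta\in\Theta$.
\item For $V\in\mathfrak V$ we have $\langle\mathrm{pr}_V\mu_0,x\rangle>0$ unless $V\perp x$.
\item For $V\in\mathfrak V$, the vector $\mathrm{pr}_V\mu_0$ has the same centralizer as $V$, and lies in $V'\in\mathfrak V$ only if $V\subset V'$. The point $\zeta_V=\mu_0-\mathrm{pr}_V\mu_0+i\,\mathrm{pr}_V\mu_0$ is generic.
\end{itemize}

A \textbf{Levi datum} of type $V=V_\tau$ is a coset $gL$ such that $L'=gLg^{-1}$ is defined over $\R$ and stable under the Cartan involution, and such that complex conjugation on the characters of $L'$ acts by $\tau$ on $\Lambda$. We always transport weights from $L$ to $L'$ by $g$. There are finitely many Levi data up to $G(\R)$-conjugacy.

The centralizer $M$ of $V$ is then a Levi factor of a real parabolic subgroup $MN$. The weight $\mu_0$ defines a parabolic subalgebra $\mathfrak q=\fl'\oplus\mathfrak u'$ of $\mathfrak m$, stable under the Cartan involution. For a character $\chi$ of $L'(\R)$, put $\xi_\chi=d\chi+\rho(\mathfrak u')$ and
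$$I(\chi)=\Ind_{MN}^GA_{\mathfrak q}(\chi).$$
This module has infinitesimal character $\xi_\chi+\rho_L$. In the good range, $L'\cap K$ acts on the highest weight line of the lowest $M\cap K$-type of $A_{\mathfrak q}(\chi)$ by $\chi^\sharp=\chi\otimes\bigwedge^{\mathrm{top}}(\mathfrak u'\cap\mathfrak s)$ (see \cite{KV}). Let $A'$ be a maximal split torus of $L'$ with Lie algebra in $\mathfrak s$.

\begin{deftn}
The character $\chi$ is \textbf{$X$-admissible} if $\xi_\chi\in\fa^*$, and $\chi^\sharp(\beta(-1))=1$ for every cocharacter $\beta$ of $A'$ orthogonal to $\fa^*$.
\end{deftn}

This property is preserved when $\chi$ is multiplied by an element of $\Lambda$.

\subsection{Generic parameters}\label{sec:generic}

\begin{prop}\label{prop:generic}
Let $V=V_\tau$. There is $\epsilon>0$ with the following property for all large $n$. Suppose that $\pi$ is in the support of $L^2(X(\R))$ and has infinitesimal character $\xi+\rho_L$, where $\xi\in V^\perp+iV$ and $|\xi-n\zeta_V|\leq3\epsilon n$. Then $\pi=I(\chi)$ for a Levi datum of type $V$ and an $X$-admissible $\chi$ with $\xi_\chi=\xi$.
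\end{prop}
\begin{proof}
Theorem 1.5 \cite{HO} says that a representation in the support, whose infinitesimal character is far enough from the walls of the roots outside $L$, is the quantization of a semisimple coadjoint orbit whose stabilizer is a real form $L'$ of $L$. Comparing infinitesimal characters, the orbit passes through a conjugate $g\xi$. Both $\tau$ and the complex conjugation of $L'$ are induced by elements of $W\sigma$ sending $\xi$ to $-\bar\xi$, so they agree on $\fa^*$. Thus $\pi=I(\chi)$ with $\chi$ unitary and $\xi_\chi=\xi$.

Suppose that admissibility fails for all $\epsilon$. Then there are a fixed Levi datum, a fixed $t=\beta(-1)$, and a sequence $\pi_n=I(\chi_n)$ in the support, such that $\chi_n^\sharp(t)=-1$ and $\xi_n/n\to\zeta=\zeta_V$. We view $\xi_n$ and $\zeta$ as imaginary linear forms on $\fg_\R$.

\textit{Localized vectors.} We construct a $t$-stable Lagrangian $\mathfrak j\subset\fl'^\perp$, definite for the Hermitian form $\zeta([Y,\bar Y])$, and unit vectors $v_n\in\pi_n^\infty$ with
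\begin{equation}\label{eq:localized}
tv_n=-v_n,\qquad\|(Y-\xi_n(Y))v_n\|=o(\sqrt n)\quad\text{for }Y\in\fl'+\mathfrak j.
\end{equation}
Let $u_n$ be a unit highest weight vector in the lowest $M\cap K$-type of $A_{\mathfrak q}(\chi_n)$. It is killed by $\mathfrak u'\cap\mathfrak k$, and has weight $\re\xi_n+\rho(\mathfrak u'\cap\mathfrak s)-\rho(\mathfrak u'\cap\mathfrak k)$. Evaluate on $u_n$ the difference of the Casimir operators of $\mathfrak m$ and $\mathfrak m\cap\mathfrak k$. The terms depending on $n$ cancel, and we get $\|(Y-\xi_n(Y))u_n\|=O(1)$ for $Y$ in $\fl'$ and in
$$\mathfrak j_M=(\mathfrak u'\cap\mathfrak k)+(\bar{\mathfrak u}'\cap\mathfrak s).$$
By commutation, the bound is $O(\sqrt n)$ for all $Y\in\mathfrak m$.

Realize $\pi_n$ on functions on the opposite nilradical $\mathfrak n^-_\R$, and let $v_n$ be the normalization of $e^{-n|y|^2/2}u_n$. Up to errors $o(\sqrt n)$, an element $Y\in\mathfrak n^-$ acts on $v_n$ by $-\partial_Y$, an element of $\mathfrak m$ acts through $u_n$, and $Y'\in\mathfrak n$ acts by multiplication by $n\zeta([Y',y])$. So for each $Y\in\mathfrak n^-_\R$ there is a unique $Y'\in i\mathfrak n_\R$ with $(Y+Y')v_n=o(\sqrt n)$. These elements $Y+Y'$ and $\mathfrak j_M$ span the required $\mathfrak j$.

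Since $\pi_n$ is weakly contained in $L^2(X(\R))$, there are unit vectors $f_n\in C_c^\infty(X(\R))$ which also satisfy (\ref{eq:localized}).

\textit{Rescaling.} For $p\in X(\R)$ and $y\in\fg_\R$ put
$$F_{n,p}(y)=e^{\xi_n(y)/\sqrt n}f_n\bigl(\exp(y/\sqrt n)p\bigr).$$
In these coordinates $-n^{-1/2}(Y-\xi_n(Y))$ becomes an operator $\nabla^n_Y$ converging to $\nabla_Y=\partial_Y-\frac12\zeta([Y,y])$. The $\nabla_Y$ with $Y\in\fl'+\mathfrak j$ form an elliptic system. Integrating over $p$ and using (\ref{eq:localized}), we find points $p_n$ and numbers $\epsilon_n\to0$ such that a multiple $F_n$ of $F_{n,p_n}$ satisfies
$$\int_{|y|\leq1}|F_n|^2=1,\qquad\int e^{-|y|}\Bigl(|F_n|^2+\epsilon_n^{-1}\sum_Y|\nabla_Y^nF_n|^2\Bigr)\leq C,$$
where $Y$ runs over a basis of $\fl'+\mathfrak j$. By the elliptic estimate, $F_n$ is bounded in $H^1_{\mathrm{loc}}$. A subsequence converges to a function $F\neq0$ killed by these $\nabla_Y$.

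Let $\fh_n$ be the stabilizer of $p_n$ in $\fg$. For a unit vector $Y\in\fh_n$, right invariance gives
\begin{equation}\label{eq:right}
\bigl(\partial_Y+\tfrac12\zeta([Y,y])-n^{-1/2}\xi_n(Y)\bigr)F_n\to0.
\end{equation}
Hence $\xi_n(Y)=O(\sqrt n)$, and $\xi_n/n$ is within $O(n^{-1/2})$ of an imaginary form $\zeta_n\in\fh_n^\perp$. Move $p_n$ by an element $1+O(n^{-1/2})$ of $G(\R)$ so that $\zeta_n\in\fl'^*$. Up to a phase this translates $F_n$ by a bounded amount, so the limit stays non-zero.

Now $\zeta_n\in\overline{G\cdot\fa^*}$ and $\zeta$ is generic. So the semisimple part of $\zeta_n$ is in $\fa^*$, and its nilpotent part is zero because orbits in $\overline{G\cdot\fa^*}$ have dimension at most $\dim G/L$. The differential of the moment map at $(p_n,\zeta_n)$ has image $\fg\cdot\zeta_n+\fa^*$. The stabilizer of this point is the annihilator of that image, which is the annihilator $\fl'_0$ of $\fa^*$ in $\fl'$. In particular the cocharacter $\beta$ fixes $p_n$, and so does $t$. Therefore
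$$F(\mathrm{Ad}(t)y)=-F(y).$$

\textit{Parity.} Denote the $(-1)$-eigenspaces of $t$ by a subscript $-$. The kernel of the differential of the moment map is $\fl'/\fl'_0$, on which $t$ acts trivially. So the odd part of the tangent space of $T^*X$ is $(\fg/\fl')_-$. This shows that the isotropic subspace $\fh_{n,-}/\fl'_-$ has half the dimension of $(\fg/\fl')_-$. Along a subsequence it converges to a real Lagrangian $\fh_-/\fl'_-$, which is transverse to the definite Lagrangian $\mathfrak j_-$. Hence
$$\fg_-=\fl'_-+\mathfrak j_-+\fh_-.$$
Since $\xi_n$ vanishes on $\fg_-$, the equations $\nabla_YF=0$ and (\ref{eq:right}) give $\partial_YF=l_Y(y_-)F$ for every $Y\in\fg_-$, with $l_Y$ a linear form. So $F$ is a Gaussian in $y_-$, and in particular even. As $F$ is odd and non-zero, this is a contradiction.
\end{proof}

\subsection{Shifting the spectrum}

Let $\mathcal C$ be spanned by the convolutions $\varphi_0*f_0$, with $\varphi_0\in C_c^\infty(G(\R))$ bi-$K$-finite and $f_0\in C_c^\infty(X(\R))$. For $f=\sum r_j\otimes f_j$ in $R\otimes_ZC_c^\infty(X(\R))$ and $\xi\in W_X\lambda_\upsilon$, put $f_{\upsilon,\xi}=\sum r_j(\xi)(f_j)_\upsilon$.

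Let $h(\xi)=r(\xi)e^{\langle\xi,a\rangle}$, with $r\in R$ and $a\in\fa^*_\R$. The polynomials on $\mathrm{Lie}(T)^*$ are free over their $W$-invariants. So $h(\xi)=\sum r_j(\xi)h_j(\xi+\rho_L)$, where $r_j\in R$ and the $h_j$ are $W$-invariant Laplace transforms of compactly supported distributions. By Arthur's multiplier theorem (Theorem III.4.2 \cite{Art}), each $h_j$ acts on $\varphi_0$, and multiplies its action in a representation by the value of $h_j$ at the infinitesimal character. For $f\in\mathcal C$ this defines $hf\in R\otimes_ZC_c^\infty(X(\R))$, and by (\ref{eq:shift})
\begin{equation}\label{eq:multiplier}
(hf)_{\upsilon,\xi}=h(\xi)f_\upsilon,\qquad(\mathsf T_\mu hf)_{\upsilon,\xi+\mu}=h(\xi)\,(\mathsf T_\mu f)_{\upsilon,\xi+\mu}.
\end{equation}
Let $m$ be the positive $W_X$-invariant measure on $\fa^*$ given by $\int h\,dm=\int\Tr h(\lambda_\upsilon)\|f_\upsilon\|^2d\upsilon$. Let $m_x$ be its restriction to $x+i\fa^*_\R$, viewed as a measure on $\fa^*_\R$.

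\begin{lem}\label{lem:contour}
Let $f\in\mathcal C$ and $\mu=n\mu_0$ with $n\geq1$. There are a polynomial $q$ without zeros on $x+i\fa^*_\R$, and finite rapidly decreasing measures $m'_V$ on the spaces $V=V_\tau$ orthogonal to $x$, such that
\begin{equation}\label{eq:contour}
\int e^{i\langle\nu,a\rangle}q(x+i\nu)\,dm_x(\nu)=\sum_Ve^{-\langle\mathrm{pr}_V\mu,a\rangle}\int_Ve^{i\langle\nu,a\rangle}dm'_V(\nu),\qquad a\in\fa^*_\R.
\end{equation}
The measure $m'_V$ comes only from those $\upsilon$ and $\xi=x-\mathrm{pr}_V\mu+i\nu$ for which $p_\mu(\xi)\,(\mathsf T_\mu f)_{\upsilon,\xi+\mu}\neq0$.
\end{lem}
\begin{proof}
Define $J(r\otimes f_1)=\langle\Tr(r)f_1,f\rangle$, so that $J(hf)=\int h\,dm$. Transposing the differential operator $\mathsf S_\mu$, we see that $J\circ\mathsf S_\mu$ is a sum of inner products with test functions, taken on the coordinates in a basis of $R$ over $Z$. Using the dual basis, $J(\mathsf S_\mu\Delta f')$ is therefore an integral over $\upsilon$ of linear forms in the vectors $f'_{\upsilon,\xi'}$. We apply this to $f'=\mathsf T_\mu hf$. By (\ref{eq:shift}) and (\ref{eq:multiplier}),
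\begin{equation}\label{eq:functional}
\int h(\xi)\,b_\mu(\xi)\Delta(\xi+\mu)\,dm(\xi)=\int h(\xi)\,dm'(\xi),
\end{equation}
where the density of $m'$ is linear in the vectors $(\mathsf T_\mu f)_{\upsilon,\xi+\mu}$. The measure $m'$ is supported on finitely many flats translated by $-\mu$.

Suppose that the complex span $x'+V_\C$ of one of the flats in (\ref{eq:functional}) misses $x$. Let $a'$ be the projection of $x-x'$ on $V^\perp$. Then $\langle\xi-x',a'\rangle$ vanishes on that flat and has no zero on $x+i\fa^*_\R$. Let $q_0$ be the product of these functions and $p_\mu$, and put $q=q_0\,b_\mu\,\Delta(\cdot+\mu)$. By Theorem \ref{theo:translation} and the choice of $\mu_0$, the polynomial $q$ has no zero on $x+i\fa^*_\R$.

Take $h=q_0\,e^{\langle\xi-x,a+sx\rangle}$ with $s>0$. The flats which remain have real parts $x-\mathrm{pr}_Vx$ on the left and $x-\mathrm{pr}_V(x+\mu)$ on the right. If $V$ is not orthogonal to $x$, the factor $e^{s\langle\xi-x,x\rangle}$ tends to zero uniformly on them as $s\to\infty$. If $V\perp x$ it equals $1$. In the limit we obtain (\ref{eq:contour}).
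\end{proof}

\begin{theo}\label{theo:spectrum}
Every irreducible representation $\pi$ weakly contained in $\mathcal H_x$ is a constituent of $I(\chi)$, for a Levi datum of type $V\perp x$ and an $X$-admissible character $\chi$ with $\xi_\chi\in x+iV$.
\end{theo}
\begin{proof}
Consider all the $I(\chi)$ with $V\perp x$, with $\chi$ $X$-admissible, and with $\xi_\chi\in x+V_\C$. They form finitely many algebraic families. Let $\varphi$ be an element of the Hecke algebra of $(\fg,K)$ which kills all of them. We show that $m_x=0$ for every $f\in\varphi\,\mathcal C$.

Let $n$ be large and $\mu=n\mu_0$. We first claim that
\begin{equation}\label{eq:gap}
m'_V\text{ vanishes on the ball }|\nu-\mathrm{pr}_V\mu|\leq2\epsilon n.
\end{equation}
Indeed, let $\xi=x-\mathrm{pr}_V\mu+i\nu$ with $\nu$ in this ball and $p_\mu(\xi)\neq0$, and let $\pi_\upsilon$ have eigenvalue $\xi+\mu$. By Proposition \ref{prop:generic}, $\pi_\upsilon=I(\chi')$ with $\chi'$ $X$-admissible. The map $f\mapsto(\mathsf T_\mu f)_{\upsilon,\xi+\mu}$ is $G(\R)$-equivariant, and its image in $I(\chi')\otimes E_\mu^*$ has infinitesimal character $\xi+\rho_L$. Filter $E_\mu^*$ by its $L$-types and apply the induction functors. By (\ref{eq:pmu}), the generalized Casimir eigenspace containing this image is $I(\chi'\mu^{-1})$, which is killed by $\varphi$. This proves (\ref{eq:gap}).

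For $V\in\mathfrak V$ orthogonal to $x$, let $V^\circ$ be the complement in $V$ of the $V'\in\mathfrak V$ which do not contain $V$. Put $m'_V=0$ if $V$ is not of the form $V_\tau$. We prove, by descending induction on $\dim V$, that $m_x|_{V^\circ}=0$ and that $m'_V=0$ for all large $n$.

Let $q_1$ be a product of real linear forms which vanishes on every $V'\not\supset V$. Apply $q_1(\partial/\partial a)$ to (\ref{eq:contour}). By the induction hypothesis only $V$ contributes. We get two finite measures $m_1$ and $m_2$ on $V$, which are polynomial multiples of $m_x|_{V^\circ}$ and $m'_V$, with
$$\widehat{m_2}(a)=e^{\langle\mathrm{pr}_V\mu,a\rangle}\,\widehat{m_1}(a).$$
If $V=0$, both vanish by (\ref{eq:gap}). Otherwise let $\nu_\perp$ be the component of $\nu$ orthogonal to $\mathrm{pr}_V\mu$. Multiply both measures by a test function of $\nu_\perp$ supported in $|\nu_\perp|<\epsilon n$, and project them to the line $\R\,\mathrm{pr}_V\mu$. The displayed relation persists. The Fourier transform of the image of $m_2$ decays exponentially on a half-line, so this measure is the boundary value of a holomorphic function on a strip. By (\ref{eq:gap}) it vanishes on an interval, so it is zero.

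Hence $m_1=0$ on $|\nu_\perp|<\epsilon n$. The polynomial $q$ has no zeros there, $q_1$ can be chosen non-zero at any given point of $V^\circ$, and $n$ is arbitrary. So $m_x|_{V^\circ}=0$, and then $m_2=0$. Choosing $q_1$ with $q_1(\mathrm{pr}_V\mu)\neq0$, we get $m'_V=0$. This completes the induction.

Thus $\varphi$ kills $\mathcal H_x$, and hence $\pi$. Let $\mathsf e$ be the idempotent of a $K$-type of $\pi$. Applying $\mathsf e$ to the direct sum of our algebraic families gives a module $\mathsf E$ which is finite over the center of $U(\fg)$. The corresponding Hecke algebra, modulo the annihilator of $\mathsf E$, embeds in a finite sum of copies of $\mathsf E$. So $\mathsf e\pi$ is a subquotient of $\mathsf E$, and by the Artin-Rees lemma it is a subquotient of one of its fibres. Therefore $\pi$ is a constituent of some $I(\chi)$ with $\xi_\chi\in x+V_\C$. Comparing infinitesimal characters gives $|\re\xi_\chi|=|x|$. Since $V\perp x$, we have $\xi_\chi\in x+iV$.
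\end{proof}

\begin{prop}\label{prop:discrete}
Suppose that $\mathcal H_x$ has an irreducible subrepresentation. Then $-1\in W_X\sigma$, and $x$ is $W_X$-regular.
\end{prop}
\begin{proof}
Choose $f\in\mathcal C$ such that $m_x$ has an atom, and let $\mu=\mu_0$. Let $\mathcal B$ be a small ball around $\mu$, on which $\langle\mathrm{pr}_V\mu,a\rangle>0$ for all $V\neq0$. Replace $a$ by $sa$ in (\ref{eq:contour}), with $a\in\mathcal B$ and $s\to\infty$. The right side tends to the mass of $m'_0$. On the left, multiplying by $e^{-is\langle\nu_0,a\rangle}$ and averaging over $\mathcal B$ isolates the atom at $\nu_0$. So the atom is at $0$ and $m'_0\neq0$. In particular $V_\tau=0$ for some $\tau$, that is, $-1\in W_X\sigma$.

Suppose that a reflection $s_\gamma\in W_X$ fixes $x$. Repeat the proof of Lemma \ref{lem:contour} with $\Tr(r/\gamma)\in Z$ in place of $\Tr(r)$. The integrand on the left of (\ref{eq:functional}) is then replaced by half its divided difference $\delta_\gamma h=(h-s_\gamma h)/\gamma$. We may enlarge $q_0$ so that $q$ is $s_\gamma$-invariant, and the function $\langle\xi-x,x\rangle$ is already invariant. It follows that
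$$\int q(x+i\nu)\,\delta_\gamma\bigl(e^{is\langle\nu,a\rangle}\bigr)\,dm_x(\nu)$$
is bounded for $a\in\mathcal B$ and $s>0$. After division by $s$, the divided difference is bounded and tends to zero off the wall of $\gamma$. On the wall it is a non-zero constant times $\langle\gamma,a\rangle e^{is\langle\nu,a\rangle}$. Averaging over $\mathcal B$ gives $m_x(\{0\})=0$, a contradiction.
\end{proof}

\section{Micro-packets}\label{sec:micro}

We write $P(\pi)$ for the perverse sheaf attached in \cite{ABV} to an irreducible representation $\pi$, after choosing a strong real form. Let $\psi$ be an Arthur parameter, and let $e$ be the nilpotent element defined by its $\mathbf{SL}(2,\C)$. By Proposition 22.9 \cite{ABV}, $e$ defines a covector $\nu_\psi$ at the geometric parameter of $\psi$, whose orbit is dense in the conormal bundle. Hence
\begin{equation}\label{eq:criterion}
\pi\in\Pi_\psi\quad\Longleftrightarrow\quad\nu_\psi\in\Ch(P(\pi)).
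\end{equation}
We shall use the fact that the characteristic variety of a complex contains that of every simple perverse sheaf occurring in its class in the Grothendieck group.

\subsection{Parabolic induction}

\begin{prop}\label{prop:real}
Let $MN$ be a real parabolic subgroup of $G$. Let $\psi_M$ be an Arthur parameter of $M$, and let $\psi$ be its composition with $\dual{M}^\Gamma\subset\dual{G}^\Gamma$. If $\pi_M\in\Pi_{\psi_M}$, then every constituent $\pi$ of $\Ind_{MN}^G\pi_M$ is in $\Pi_\psi$.
\end{prop}
\begin{proof}
Let $\iota$ be the inclusion of the varieties of geometric parameters. Parabolic induction is transpose to $\iota^*$ up to signs (see Chapter 26 \cite{ABV} and Section 4 \cite{AIMV}). So $P(\pi_M)$ occurs in the class of $\iota^*P(\pi)$. The image of $\iota$ is open and closed in the fixed locus of a generic central cocharacter of $\dual{M}^\Gamma$. Let $P(\pi)^{!*}$ be the corresponding hyperbolic restriction \cite{Br}. It has the same class as $\iota^*P(\pi)$, so its characteristic variety contains $\nu_{\psi_M}$.

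A germ of a function on the fixed locus extends to an invariant function, and hyperbolic restriction commutes with the vanishing cycles of invariant functions \cite{Ri}. Hence $\Ch(P(\pi)^{!*})$ is contained in the set of invariant covectors of $\Ch(P(\pi))$. The invariant extension of $\nu_{\psi_M}$ is $\nu_\psi$, and (\ref{eq:criterion}) applies.
\end{proof}

\subsection{The weakly fair range}

Fix a Levi datum of type $V=V_\tau$ and a character $\chi$ as in Theorem \ref{theo:spectrum}, and write $\xi=\xi_\chi$. The module $A_{\mathfrak q}(\chi)$ is in the weakly fair range. For a large $n$ put
$$\mu=n(\mu_0-\mathrm{pr}_V\mu_0)\in2\Lambda,\qquad\chi'=\chi\mu,\qquad\xi'=\xi+\mu.$$
Then $\chi'$ is unitary and in the good range.

The packets of essentially principal unipotent parameters consist of characters (Theorem 4.11 \cite{Ara}). Cohomological induction in the good range carries such a packet of $L'$ to a packet of $M$. This is Corollary 4.18 \cite{Ara} for the parameters of \cite{AJ}, and Remark 4.5.2 \cite{AIMV} in general. So there is an Arthur parameter $\psi'$ of $M$ with
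\begin{equation}\label{eq:good}
A_{\mathfrak q}(\chi')\in\Pi_{\psi'},\qquad\psi'|_{\mathbf{SL}(2,\C)}=\psi_X,\qquad\psi'(z)=z^{\xi'}\bar z^{\tau\xi'}\quad(z\in\C^\times).
\end{equation}
Moreover (\ref{eq:good}) still holds if $\psi'$ is twisted by a cocycle of $\Gamma$ in $Z(\dual{L})$ which defines the trivial character of $L'(\R)$. Given such a $\psi'$, define $\psi$ by replacing $\xi'$ with $\xi$, keeping $\psi_X$ and $\psi(j)=\psi'(j)$. This is an Arthur parameter because $\mu\in2\Lambda$ and $\tau\mu=-\mu$.

\begin{prop}\label{prop:fair}
Every constituent $\pi$ of $A_{\mathfrak q}(\chi)$ is in the packet $\Pi_\psi$ of $M$.
\end{prop}
\begin{proof}
Put $\eta=\xi+\rho_L$ and $\eta'=\xi'+\rho_L$. The geometric parameters of $\psi$ and $\psi'$ have the same first coordinate. By Proposition 6.16 \cite{ABV}, we may work on flag varieties of the connected centralizer of $\exp(2\pi i\eta)$ in $\dual{M}$. This group contains $\dual{L}$. Let $B'$ be its Borel subgroup defined by the regular element $\eta'$.

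Choose simple reflections so that $\eta_0=\eta$ and $\eta_i=s_i\eta_{i-1}$ form a shortest path to a dominant $\eta_k$. By the vanishing theorem in the weakly fair range \cite{KV}, $A_{\mathfrak q}(\chi)$ is the value at $\eta$ of the coherent family through $\pi_0=A_{\mathfrak q}(\chi')$. So we can choose successively irreducible representations $\pi_i$ of infinitesimal character $\eta'$ such that $\pi_i$ occurs in $s_i\cdot\pi_{i-1}$, and $\pi$ occurs in the value at $\eta_i$ of the coherent family through $\pi_i$. In particular $\pi$ is the translate of $\pi_k$. By Propositions 8.8 and 16.6 \cite{ABV}, $P(\pi_k)$ is the pull-back of $P(\pi)$.

Let $\varpi_i$ be the $\mathbb P^1$-fibration of type $s_i$. By Propositions 16.13 and 17.16 \cite{ABV}, $P(\pi_{i-1})$ equals $P(\pi_i)$ or occurs in $\varpi_i^*\varpi_{i*}P(\pi_i)$. Start from $(B',e)\in\Ch(P(\pi_0))$, and apply $k$ times the estimate for the characteristic variety of a proper direct image. We obtain a point $(\mathcal F,e)\in\Ch(P(\pi))$, where the canonical flat $\mathcal F$ belongs to the projective variety
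$$\mathcal Y=\bigl\{\mathcal F\in\overline{B'\cdot\mathcal F(\eta)}:e\in\mathfrak n(\mathcal F)\bigr\}.$$
Here $\mathcal F(\eta)$ is the canonical flat through $\eta$, and $\mathfrak n(\mathcal F)$ is the nilradical of the stabilizer of $\mathcal F$. By (\ref{eq:criterion}) it remains to show that $\mathcal Y=\{\mathcal F(\eta)\}$.

The cocharacter $\mu$ acts on $\mathcal Y$, and its centralizer is $\dual{L}$. A fixed point is conjugate under $B'\cap\dual{L}$ to the flat of a Weyl conjugate $\tilde\eta$ of $\eta$. By the closure relation, $\tilde\eta-\eta$ is a sum of roots of $\mathfrak q$. Write $\re\tilde\eta=x_1+h_1$, with $x_1$ central in $\dual{\fl}$ and $h_1$ in its derived algebra. Then
$$\langle x_1,x\rangle\geq|x|^2,\qquad|x_1|^2+|h_1|^2=|x|^2+|\rho_L|^2.$$
The element $e$ is principal in $\dual{\fl}$ and lies in $\mathfrak n(\mathcal F)$. So $h_1$ is regular and integral for $\dual{\fl}$, and $|h_1|\geq|\rho_L|$. It follows that $x_1=x$ and that $h_1$ is conjugate to $\rho_L$ under $\dual{L}$. Since $e$ lies in a single Borel subalgebra of $\dual{\fl}$, the fixed point is $\mathcal F(\eta)$. A projective variety with a linear action of $\C^\times$ and a single fixed point is a point.
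\end{proof}

\subsection{The dual group of $X$}\label{sec:dual}

Fix a pinning of $\dual{G}$, and write $\dual{G}^\Gamma=\dual{G}\rtimes\{1,\delta\}$ with $\delta$ preserving the pinning. The morphism $\psi_X$ is the one defined by the pinning. Let $\dual{A}\subset\dual{T}$ be the torus with Lie algebra $\fa^*$.

By \cite{KS}, the group $\dual{G}_X$ has maximal torus $\dual{A}$ and Weyl group $W_X$, and commutes with $\psi_X$. It is generated by $\dual{A}$ and one subgroup of rank one for each spherical root $\gamma$. If $\gamma$ is proportional to a root of $G$, this is the subgroup attached to the corresponding root of $\dual{G}$. Otherwise the support of $\gamma$ has one of two types, and the subgroup lies in the corresponding standard Levi subgroup of $\dual{G}$. We describe it up to isogeny, in a basis of the standard representation obtained from the highest weight vector by the lowering operators of the pinning.
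\begin{itemize}
\item Type $D_k$, $k\geq2$, with $\gamma$ proportional to $\varepsilon_1$. The subgroup is the $\mathbf{SO}(3)\subset\mathbf{SO}(2k)$ acting on the span of $e_1$, $e_k-e_{-k}$ and $e_{-1}$.
\item Type $B_3$, with $\gamma$ proportional to $\varepsilon_1+\varepsilon_2+\varepsilon_3$. The subgroup is the $\mathbf{SL}(2)\subset\mathbf{Sp}(6)$ acting by the same matrices on the three planes $\langle e_i,e_{i+3}\rangle$.
\end{itemize}
Except in type $D_2$, these choices are forced by commutation with $\psi_X$. In type $D_2$ we follow the normalization of \cite{Kn19}. Thus $\dual{G}_X$ is stable under $\delta$, and we put $\dual{G}_X^\Gamma=\dual{G}_X\rtimes\{1,\delta\}$.

Consider the direct sum of the simple $\dual{G}$-modules, with highest weight vectors permuted by $\delta$. For each weight $\beta$ of $\dual{T}$, let $v_\beta$ be the extremal vector of weight $\beta$ obtained from a highest weight vector by divided powers of the lowering operators. These vectors are compatible with Cartan products and with restriction to standard Levi subgroups.

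\begin{lem}\label{lem:extremal}
Let $\beta$ be an $L$-dominant weight of $\dual{T}$ which is trivial on $\dual{A}$. If $y\in\dual{G}_X^\Gamma$ normalizes $\dual{A}$, then $yv_\beta=v_{y\beta}$.
\end{lem}
\begin{proof}
The normalizer of $\dual{A}$ normalizes $\dual{L}$ and commutes with $\psi_X$, so it permutes these weights $\beta$. It is enough to check the formula on generators. It is clear for $\dual{A}$ and for $\delta$. It remains to consider a representative $n_\gamma$ of each simple reflection. If $\gamma$ is proportional to a root, then $\langle\gamma,\beta\rangle=0$, and the whole subgroup of rank one fixes $v_\beta$.

In type $D_k$ we have $\beta=(0,\beta_2,\dots,\beta_k)$. The vector $v_\beta$ is a Cartan product of the vectors $e_2\wedge\dots\wedge e_i$, $i\leq k$, and $e_2\wedge\dots\wedge e_{k-1}\wedge e_{-k}$. The element $n_\gamma$ fixes $e_2,\dots,e_{k-1}$ and exchanges $e_k$ with $e_{-k}$, so the formula holds.

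In type $B_3$, take $n_\gamma e_i=e_{i+3}$ and $n_\gamma e_{i+3}=-e_i$. The weight $\beta$ is a sum of copies of $(1,0,-1)$, $(2,-1,-1)$ and $(1,1,-2)$. The corresponding vectors are
$$e_1\wedge e_4,\qquad e_1\cdot(e_1\wedge e_4\wedge e_5),\qquad e_4\cdot(e_1\wedge e_2\wedge e_4).$$
The element $n_\gamma$ fixes the first and exchanges the other two.
\end{proof}

\begin{prop}\label{prop:factor}
The parameter $\psi'$ in (\ref{eq:good}) can be chosen $X$-distinguished.
\end{prop}
\begin{proof}
We already have $\psi'(\C^\times)\subset\dual{A}$. Choose $y_0\in\dual{G}_X^\Gamma-\dual{G}_X$ acting on $\dual{A}$ by $\tau$. Then $c=\psi'(j)y_0^{-1}$ centralizes $\dual{A}$ and $\psi_X$, so
$$c\in Z(\dual{L})=\mathrm{Hom}(\pi_1(L'),\C^\times).$$
Let $\Pi_0\subset\pi_1(L')$ be the annihilator of $\fa^*$, and let $\Pi_1$ be the image of $X_*(A')$. The torus $\dual{A}$ consists of the characters trivial on $\Pi_0$. We claim that $c$ is trivial on $\Pi_0\cap\Pi_1$.

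An element of this intersection is represented by a cocharacter $\beta$ of $A'$ orthogonal to $\fa^*$. Using the real Weyl group of $L'$, we may take $\beta$ dominant for a minimal real parabolic subgroup of $L'$. As a weight of $\dual{T}$, it is then $L$-dominant and fixed by $\psi'(j)$.

Let $M_1$ be the centralizer of $A'$ in $G$. The module $A_{\mathfrak q}(\chi')$ is the Langlands quotient attached to a relative discrete series $\sigma_1$ of $M_1(\R)$, whose lowest $M_1\cap K$-type has highest weight $\chi'^\sharp$ (Theorem 6.16 \cite{VZ}; see also Chapter XI \cite{KV}). Since $\chi'$ is $X$-admissible, $\sigma_1(\beta(-1))=1$.

The Langlands parameter $\varphi_1$ of $\sigma_1$ is the image of that of the character of $L'$ being induced. So $\varphi_1(j)$ differs from $\psi'(j)$ by an element of the derived group of $\dual{L}\cap\dual{M_1}$, and such an element fixes $v_\beta$. The action of $\varphi_1$ on the line $\C v_\beta$ is the parameter of the central character $\sigma_1\circ\beta$ of $\R^\times$. Therefore $\psi'(j)v_\beta=v_\beta$. By Lemma \ref{lem:extremal} we also have $y_0v_\beta=v_\beta$. So $\beta(c)=1$, as claimed.

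Hence there is $c'\in Z(\dual{L})$ which is trivial on $\Pi_1$ and equal to $c^{-1}$ on $\Pi_0$. The group $\Pi_1$ contains all the Galois norms in $\pi_1(L')$, so $c'$ is a cocycle of $\Gamma$. The character of $L'(\R)$ which it defines is trivial on the identity component and on $A'(\R)$. These generate $L'(\R)$, so it is trivial. We may therefore replace $\psi'(j)$ by $c'\psi'(j)$, which lies in $\dual{A}\,y_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
The representation $\pi$ is weakly contained in some $\mathcal H_x$. By Theorem \ref{theo:spectrum}, it is a constituent of $\Ind_{MN}^G\pi_M$, where $\pi_M$ is a constituent of $A_{\mathfrak q}(\chi)$ and $\chi$ is $X$-admissible. Choose $\psi'$ as in Proposition \ref{prop:factor}. Then $\psi$ is $X$-distinguished as well, and Propositions \ref{prop:fair} and \ref{prop:real} give $\pi\in\Pi_\psi$. This proves $(i)$.

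If $\pi$ is a subrepresentation of $L^2(X(\R))$, we may choose $x$ with $\pi\subset\mathcal H_x$. By Proposition \ref{prop:discrete}, $-\tau\in W_X$ and $x$ is regular. Since $-\tau$ fixes $x$, we have $\tau=-1$. The centralizer of $\psi(\C^\times)$ in $\dual{G}_X$ is $\dual{A}$, and $\psi(j)$ acts on it by inversion. This proves $(ii)$.
\end{proof}

\end{document}
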